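# Weighting by the Brownian loop soup changes the central charge of a Liouville random surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liouville quantum gravity (LQG) with matter central charge $\mathbf c$ is supposed to differ from pure LQG by the weight $(\det\Delta)^{-\mathbf c/2}$, which is formally the partition function of a Brownian loop soup. Ang, Park, Pfeffer and Sheffield verified this for finite-dimensional smoothings of LQG. They asked whether it holds for the surface itself, when only the loops are regularized. We prove that it does for every $\mathbf c\in(0,1)$, with the cutoff placed on the quantum area of clusters of loops. A quantum disk of central charge $\mathbf c$, weighted by the reciprocal of the regularized partition function and by an area counterterm, converges in its conformal embedding to the $\sqrt{8/3}$-quantum disk.

## 1 Introduction

An LQG surface has two descriptions. In Polyakov's, a surface of matter central charge $\mathbf c$ is a "uniformly random" surface weighted by $(\det\Delta)^{-\mathbf c/2}$. In that of David and Distler–Kawai, which has been made rigorous, its area measure is $\mu_h=e^{\gamma h}d^2z$ for a variant $h$ of the Gaussian free field (GFF), where
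$$\mathbf c=25-6Q^2,\qquad Q=\frac\gamma2+\frac2\gamma. \tag{1.1}$$
Pure gravity, $\mathbf c=0$, corresponds to $\gamma=\sqrt{8/3}$. If the descriptions agree, then weighting an LQG surface by a power of its own Laplacian determinant must change $\gamma$.

Ang, Park, Pfeffer and Sheffield [APPS] took two steps in this direction. On a smooth surface, they identified $(\det\Delta)^{-\mathbf c/2}$ with a truncated loop soup partition function, up to area and boundary counterterms. They also showed that the determinant shifts the central charge of a finite-dimensional smoothing of LQG, on which it is an explicit Gaussian density.

Their Question 7.3 asks whether one can leave the surface unsmoothed, truncate the loops in its own geometry, and see the central charge change in the limit. Such a weight is not Gaussian. It interacts strongly with the field at the cutoff scale, and it makes no reference to the new value of $\gamma$. We prove a theorem of this kind.

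**Definition 1.1.** Let $\mu$ be a finite measure on the unit disk $\mathbb D$. Sample a Brownian loop soup of intensity $\mathbf c$, meaning a Poisson process whose intensity measure is $\mathbf c/2$ times the Brownian loop measure. The *area* of a cluster is the $\mu$-measure of the region inside its outer boundary. The *regularized partition function* is
$$Z_\delta(\mu)=\mathbb P[\text{no cluster has area greater than }\delta]^{-1}.$$

The truncated partition function of [APPS] is the reciprocal of the probability that there is no large loop. Definition 1.1 replaces "loop" by "cluster". It depends only on the area measure and the conformal structure.

We embed a rooted quantum disk in $\mathbb D$ so that the root is $1$ and the cube roots of unity cut the boundary into arcs of equal quantum length. We write $\nu_h$ for its boundary measure.

**Theorem 1.2.** *Let $\mathbf c\in(0,1)$, let $\gamma\in(\sqrt{8/3},2)$ satisfy (1.1), and let $\mathbf P$ be the law of the $\gamma$-quantum disk of perimeter one. There are constants $\lambda,K\in(0,\infty)$, depending only on $\mathbf c$, with the following properties. For each $\delta>0$,*
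$$d\mathbf P_\delta\ \propto\ e^{\lambda\mu_h(\mathbb D)/\delta}\,Z_\delta(\mu_h)^{-1}\,d\mathbf P \tag{1.2}$$
*defines a probability measure. As $\delta\to0$, the pair $(\mu_h,\nu_h)$ under $\mathbf P_\delta$ converges in law to $(K\mu',\nu')$, for the weak topology on measures on $\overline{\mathbb D}$. Here $\mu'$ and $\nu'$ are the area and boundary measures of the $\sqrt{8/3}$-quantum disk of perimeter one.*

We make three observations.

1. Read backwards, (1.2) says that LQG of central charge $\mathbf c$ is *exactly* the law $\mathbf P_\delta$ weighted by the loop soup partition function and an area counterterm. The theorem says that $\mathbf P_\delta$ is asymptotically pure LQG. This is Polyakov's description.
2. Each $\mathbf P_\delta$ is equivalent to $\mathbf P$, so it has the small-scale geometry of $\gamma$-LQG. The theorem exhibits a flow between two values of the central charge, with no expansion in a small parameter.
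3. We do not settle every version of the question. We treat the passage between $\mathbf c\in(0,1)$ and $0$, on the disk, with the cluster cutoff. Other cases are listed in Section 9.

To our knowledge, no earlier result changes $\gamma$ by weighting an unsmoothed LQG surface. The loop expansion of [APPS] was extended to Lipschitz conformal factors in [PPS], and heat trace asymptotics for LQG appear in [BW, BK]. Weighting by CLE nesting statistics creates logarithmic singularities but preserves $\gamma$ [HL]. That $O(n)$ models with small loops have the partition function exponents of pure gravity is classical for planar maps [BBG]. The known convergence theorems for embedded maps, such as [HS2, HY, OA], concern particular discrete models.

The difficulty is that $\mathbf P_\delta$ gives no usable description of the field. We probe its conformal structure with an independent $\mathrm{SLE}_6$ and peel the surface along that curve. This idea is due to Curien [Cu], whose results for triangulations are conditional on a bound for the drift of the peeling point (see also [MR]). We control the drift by restarting the curve at an intermediate scale and using a five-point inequality. Our peeling steps are the CLE explorations of [MSW], used in chunks as in [Mi]. The last part of the proof is a rigidity argument, related in spirit to [GM2, HS1].

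**Outline.** Section 2 states the results we use. Section 3 computes the weighted partition function, and Section 4 constructs the peeling. Section 5 shows that boundary lengths evolve as in pure LQG. Section 6 rules out degeneration of the embedding. Section 7 proves the rigidity statement, and Section 8 proves Theorem 1.2.

## 2 Recalling the inputs

Set $\kappa=\gamma^2$ and $\alpha=4/\kappa\in(1,3/2)$. Length, perimeter and area are quantum unless stated otherwise. Diameters are Euclidean.

**(Q) Quantum disks** [DMS, AG, ARS]. The law of a rooted quantum disk is invariant under moving the root by a given length. Multiplying lengths by $\ell$ multiplies areas by $\ell^2$. At perimeter one, the area $A$ is inverse gamma with shape $4/\gamma^2$. We write $A'$ for the case $\gamma^2=8/3$.

Suppose the disk is biased by area and embedded with an area-typical point at $0$. Its field is then a free boundary GFF plus $\gamma\log|z|^{-1}$, weighted by its perimeter to the power $4/\gamma^2-1$ and shifted to have the prescribed perimeter.

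**(B) The loop soup** [SW]. The outer boundaries of the outermost clusters form a $\mathrm{CLE}_\kappa$, which has finitely many loops of diameter above any $r>0$. By the Harris inequality, with positive probability it has none. The zero-one law then shows that the clusters formed by Brownian loops of diameter less than $r$ have maximal diameter tending to $0$ as $r\to0$.

**(L) Loop lengths** [ACSW, Section 4], building on [MSW, BBCK, CCM]. Let $\beta=\alpha+\frac12$. Let $X$ be the centered Lévy process with Lévy measure $u^{-1-\beta}du$ on $(0,\infty)$, and let $\tau$ be its hitting time of $-\ell$. On a $\gamma$-quantum disk of perimeter $\ell$, the lengths of the loops of an independent $\mathrm{CLE}_\kappa$ have the law of the jumps of $X$ before $\tau$, weighted by $\tau^{-1}/\mathbb E[\tau^{-1}]$. Given the lengths, the loops enclose independent quantum disks, which carry all the area.

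**(E) Exploring the CLE** [MSW], see also [Mi, Sections 2 and 4]. Run the symmetric $\mathrm{SLE}_\kappa(\kappa-6)$ exploration from the root toward a boundary target, in quantum natural time. Let $\Delta^L,\Delta^R$ be the changes in the left and right boundary lengths from the tip to the target. Upward jumps discover CLE loops, and downward jumps cut off *pockets*.

On the quantum half-plane, $\Delta^L$ and $\Delta^R$ are i.i.d. $\alpha$-stable processes, and the loops and pockets bound independent quantum disks given their perimeters. On a disk of perimeter $\ell$, let $T$ be a stopping time at which the target has not been swallowed. The explored surface has the half-plane law weighted by $(\ell_T/\ell)^{-1-\alpha}$, where $\ell_T=\ell+\Delta^L_T+\Delta^R_T$. Given the explored surface, the unexplored domain is a quantum disk of perimeter $\ell_T$ rooted at the tip. It and the pockets contain independent CLEs.

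**(P) $\mathrm{SLE}_6$ on pure LQG** [GM1]. Draw an independent chordal $\mathrm{SLE}_6$ on a $\sqrt{8/3}$-quantum disk of perimeter $\ell$, and let $(L_t,R_t)$ be its left and right boundary lengths. Up to time $t$, their law is that of two independent $3/2$-stable processes with no upward jumps, weighted by $((L_t+R_t)/\ell)^{-5/2}$ and restricted to staying positive. Both tend to $0$ at the terminal time. The jumps correspond to the *bubbles* cut off by the curve. Given $(L,R)$, these are independent quantum disks rooted at their closing points.

**(S) Geometry of $\mathrm{SLE}_6$.** We use locality, target invariance and Cardy's formula [LSW]. The curve follows any given simple path uniformly closely with positive probability, and it can be made to land near the path's endpoint on the boundary [TY, MW]. It has no triple points and no boundary double points [MW]. It misses any given point other than its endpoints. Its bubbles are Jordan domains, and the times at which it closes bubbles are dense.

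Every boundary hitting time is a limit of boundary hitting times that close bubbles, since the set of hitting times is perfect and nowhere dense. Apply this after a rational time between the two visits to a double point. It follows that every pair $s<t$ with $\eta(s)=\eta(t)$ is a limit of such pairs in which $t$ closes a bubble.

Branching $\mathrm{SLE}_6$ consists of a chordal curve together with independent branching curves in its bubbles. It determines a continuous space-filling $\mathrm{SLE}_6$ loop by a topological rule, and that loop fills each bubble during one time interval [MS, GHS].

## 3 Computing the weighted partition function

Decorate a $\gamma$-quantum disk of any perimeter with an independent loop soup. Weight the pair by
$$\prod e^{\lambda y/\delta}\mathbf 1_{y\le\delta}, \tag{3.1}$$
where $y$ runs over the areas inside the CLE loops, and normalize. We call the result a *weighted disk*. At perimeter one its field has law $\mathbf P_\delta$.

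Given the field, the soup in a weighted disk is a Poisson process conditioned on a decreasing event. By the Harris inequality, it is stochastically dominated by the unconditioned soup. We refer to this as *domination*.

To choose $\lambda$, let $\mathsf n(du,dy)=u^{-1-\beta}du\,\mathbb P(u^2A\in dy)$ and
$$\Psi(a,\lambda)=\int\big(e^{au+\lambda y}\mathbf 1_{y\le1}-1-au\big)\,\mathsf n(du,dy).$$
This is finite because $1<\beta<\min(2,2\alpha)$, $\mathbb EA<\infty$, $\mathbb P(A>t)=O(t^{-\alpha})$, and $\mathbb P(u^2A\le1)$ has a Gaussian tail in $u$. It is strictly convex in $a$ and tends to $\infty$ as $a\to\pm\infty$. It increases strictly to $\infty$ with $\lambda$, and $\Psi(0,0)<0$. Hence there is a unique pair $(a,\lambda)$ with $\lambda>0$ and
$$\Psi(a,\lambda)=\partial_a\Psi(a,\lambda)=0.$$
We fix this pair. Let $F(\ell)$ be the expectation of (3.1) for perimeter $\ell$ and $\delta=1$.

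**Proposition 3.1.** *The function $\ell^{-1-\alpha}e^{-a\ell}F(\ell)$ is finite, decreasing, and asymptotic to a constant times $\ell^{-5/2}$. For the weighted disk with $\delta=1$ and $\ell\to\infty$, the area divided by $\ell^2$ converges in law to $KA'$ for a constant $K$. The longest CLE loop has length $o(\ell)$ in probability.*

*Proof.* Mark the jumps of $X$ in (L) with the enclosed areas. Since $\Psi(a,\lambda)=0$, the process $e^{aX_t}\prod_{s\le t}e^{\lambda y_s}\mathbf 1_{y_s\le1}$ is a mean-one martingale. Under the tilted law $\widetilde{\mathbb P}$, the marked jumps have intensity $e^{au+\lambda y}\mathbf 1_{y\le1}\mathsf n$. The Laplace exponent of $-X$ is $\varphi(\theta)=\Psi(a-\theta,\lambda)$, so $X$ is centered with finite variance $\sigma^2$.

We have $\mathbb E[\tau^{-1}]\propto\ell^{-\beta}$ and $\widetilde{\mathbb E}[e^{-q\tau}]=e^{-\ell\varphi^{-1}(q)}$. Therefore
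$$F(\ell)=C\ell^\beta e^{a\ell}\,\widetilde{\mathbb E}[\tau^{-1}],\qquad \widetilde{\mathbb E}[\tau^{-1}]=\int_0^\infty e^{-\ell\theta}\varphi'(\theta)\,d\theta\sim\sigma^2\ell^{-2}.$$
This proves the first assertion.

Under $\widetilde{\mathbb P}$, the variable $\tau/\ell^2$ converges to a Brownian hitting time, with density proportional to $t^{-3/2}e^{-1/(2\sigma^2t)}$. The reciprocal of this limit has mean $\sigma^2$, so $\ell^2/\tau$ is uniformly integrable. After weighting by $\tau^{-1}$, the limit is inverse gamma with shape $3/2$. By the law of large numbers, the area is asymptotic to a positive constant times $\tau$. Finite variance makes the largest jump $o(\ell)$. ∎

For general $\delta$, let $\mathsf z(\ell)$ be a multiple of $\ell^{-1-\alpha}e^{-a\ell/\sqrt\delta}F(\ell/\sqrt\delta)$. We normalize it so that, as $\delta\to0$,
$$\ell^{5/2}\mathsf z(\ell)\to1\quad\text{uniformly for }\ell\text{ bounded away from }0. \tag{3.2}$$

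## 4 Peeling the surface along $\mathrm{SLE}_6$

A *step of size $x$* is the exploration (E), started at a boundary point of the unexplored domain and stopped when $|\Delta^L|$ or $|\Delta^R|$ first exceeds $x$. It ends with a jump, which adds one filled loop or one pocket. The set explored in the step before this jump is its *core*. The boundary of the core is covered by three arcs of length at most $4x$. Each arc lies on the boundary of the last pocket, or of the unexplored domain before or after the step.

Let $\zeta$ be an $\mathrm{SLE}_6$ aimed at the target. To *peel along $\zeta$*, take a step at its starting point. Run $\zeta$ until it hits the closure of the unexplored domain, take a step at the prime end it hits, and repeat. The curve moves freely through the explored set and ignores the CLE. In all our explorations, an arc of fixed length around the target stays unexplored until the last step. The unexplored domain is always a component of the complement of the curves, the cores and the filled loops.

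At the end we fill the pockets and the unexplored domain with independent CLEs. Given $h$ and the driving functions of the curves, the result is a $\mathrm{CLE}_\kappa$. So the driving functions are independent of the field and the CLE, and this remains true after weighting by (3.1).

**Lemma 4.1.** *Let $U\subset\mathbb D$ be a random simply connected domain such that $(U,h)$ is a $\gamma$-quantum disk. Then $U$ is a Hölder domain. Moreover, outside an event of probability $O(x^3)$, if its perimeter is at most $1/x$ then every boundary arc of length at most $4x$ has diameter at most $Cx^{\theta}$. The constants $C,\theta>0$ depend on the field $h$ but not on $U$.*

*Proof.* Let $f:\mathbb D\to U$ be the embedding described in (Q), with field $g$. For a dyadic arc $I$ of generation $n$, let $\phi_I$ be a radial bump of mass one on a ball of radius $|I|/10$. Its center $z_I$ lies above $I$ at depth comparable to $|I|$. Put $X_I=(g,\phi_I)+Q\log|I|$.

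By scale invariance of the free field, the variables $\nu_g(I)e^{-\gamma X_I/2}$ have negative moments of all orders, uniformly in $I$. Also, before normalizing the perimeter, $\sum_I\mathbb E\,\nu_g(I)^p$ decays geometrically in $n$ for some $p>1$ [RV]. The weightings in (Q) have a moment of order greater than one.

Markov's and Hölder's inequalities now give constants $b,\theta_1>0$ such that, for any fixed $\theta_2>0$, with probability $1-O(x^3)$ all $I$ satisfy
$$\nu_g(I)\le x^{-b}2^{-\theta_1n},\qquad e^{\gamma X_I/2}\le(x2^{-n})^{-\theta_2}\nu_g(I).$$
Take $\theta_2$ small. Then $e^{X_I}$ decays geometrically in $n$. If also $\nu_g(I)\le4x$, interpolating between the two bounds on $\nu_g(I)$ gives $e^{X_I}\le C(x2^{-n})^{\theta_3}$ with $\theta_3>0$.

Let $s=|I||f'(z_I)|$. By Koebe's theorem, $f_*\phi_I$ is a bump at scale $s$ with uniformly bounded rescaled derivatives. By Gaussian concentration, almost surely $(h,\phi)\ge M\log s-C$ for all such bumps $\phi$, with $M,C$ depending on $h$. The change of coordinates gives
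$$X_I=(h,f_*\phi_I)+Q\log s\ge(M+Q)\log s-C.$$
So the image of the Whitney region above $I$ has diameter at most $Ce^{X_I/(M+Q)}$. Both claims follow by summing along chains of Whitney regions. ∎

**Proposition 4.2.** *Peel a weighted disk of perimeter $\ell$ along independent $\mathrm{SLE}_6$ curves, stopping by a rule that depends on the explored surface and the curves in it.*

*(a) Given the explored surface, the unexplored domain is a weighted disk with the current perimeter $\ell_T$. At the time a pocket is cut off, it is a weighted disk, conditionally independent of the rest given its perimeter.*

*(b) Until the target is swallowed, the law of the explored surface is $\mathsf z(\ell_T)/\mathsf z(\ell)$ times a measure that does not depend on $\ell$.*

*(c) After a linear time change, a domain of perimeter $\ell$ splits into a left part of perimeter $s$ and a right part of perimeter $\ell-s$ at rate $\mathsf z(s)\mathsf z(\ell-s)\mathsf z(\ell)^{-1}ds$.*

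*Proof.* First omit the weight, and argue by induction on the steps. A step is glued to the explored surface by length, along the boundary of a Hölder domain. That boundary is removable [JS], so the two surfaces determine their union.

The components of the interior of the explored set are simply connected. By locality, the conditional law of $\zeta$ until it exits such a component depends only on the conformal structure of that component. The next peeling point is therefore chosen using only the explored surface and fresh randomness. By re-rooting invariance and (E), the statements hold with $\ell^{-1-\alpha}$ in place of $\mathsf z(\ell)$.

The weight (3.1) factors over the discovered loops, the pockets and the unexplored domain. This gives (a). It also multiplies $\ell^{-1-\alpha}$ by $F(\ell/\sqrt\delta)$ in (b) and (c). The remaining factor $e^{a\ell/\sqrt\delta}$ cancels in (c). In (b) it contributes a function of $\ell_T-\ell$, which we absorb into the measure. ∎

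**Lemma 4.3.** *For fixed $\delta$, the largest diameter of a core tends to $0$ in probability as $x\to0$.*

*Proof.* By absolute continuity we may omit the weight. Each step explores area at least $x^2$ with conditional probability bounded below, so there are $O(x^{-2})$ steps in probability. A quantum disk of perimeter above $1/x$ has area above $1/x$ except with probability $O(x^3)$, so with high probability none occurs. Apply Lemma 4.1 and a union bound. ∎

From now on, limits are taken along subsequences, in the order $x\to0$, $\delta\to0$, $\epsilon\to0$. By a diagonal argument we may take $x=x(\delta)$ as small as we need.

## 5 Identifying the boundary lengths

Consider a weighted disk of perimeter $\ell>4\epsilon$, with a target at length more than $2\epsilon$ from the root. A *block* peels along a fresh $\mathrm{SLE}_6$ in this disk until one of the following happens:

1. The explored set touches the boundary at length more than $\epsilon$ from the root.
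2. The unexplored perimeter exceeds $\ell+\epsilon$.

We call the block a *split* if it ends by touching at length more than $2\epsilon$ from the root. A split leaves two *pieces*, the unexplored domain and the last pocket. Any other block leaves one piece, the unexplored domain. Each piece is rooted at the final tip.

By Proposition 3.1, we may ignore the event that a CLE loop is longer than $\epsilon$. Each piece then has at most $4\epsilon$ of new boundary. The length changes $\Delta=(\Delta^L,\Delta^R)$ lie in $[-2\epsilon,3\epsilon]^2$ except after a split. Write $\bar\Delta=\Delta^L+\Delta^R$.

Proposition 4.2 provides two measures $\Pi$ and $G$ on this square. They do not depend on $\ell$ and are symmetric under exchange of the coordinates. The measure $\Pi$ describes the outcome of a block that is not a split, and $G$ is the occupation measure of $\Delta$ before the block ends. Summing over outcomes gives
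$$(1-o(1))\,\mathsf z(\ell)=\int\mathsf z(\ell+\bar\Delta)\,d\Pi+\iint_{2\epsilon}^{\ell-2\epsilon}\mathsf z(s+\Delta^L)\,\mathsf z(\ell-s+\Delta^R)\,ds\,dG. \tag{5.1}$$
Taking $\ell=5\epsilon$ shows that $|\Pi|\le C$ and $|G|\le C\epsilon^{3/2}$. We pass to a limit as $\delta\to0$, so that (5.1) holds exactly with $\mathsf z(\ell)=\ell^{-5/2}$.

The next lemma says that the curve cannot merely creep along the boundary.

**Lemma 5.1.** *Every such limit satisfies $|G|\ge C^{-1}\epsilon^{3/2}$.*

*Proof.* Take any five boundary points of a disk. For each of them, send it to $\infty$ and its two neighbours to $0$ and $1$, and let $d$ be the distance between the other two points. We claim that one of the five values of $d$ is at least $1/6$.

Place the points at $\infty,0,u,u+v,1$, and put $w=1-u-v$. By symmetry assume $u\ge w$. The values of $d$ at $\infty$, $u$ and $1$ are
$$v,\qquad \frac{uv}{(u+v)(v+w)},\qquad \frac{uw}{v+w}.$$
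If $v<1/3$, then $u>1/3$ and the last two values sum to at least $1/3$. This proves the claim.

An $\mathrm{SLE}_6$ from $\infty$ first hits $[0,1]$ at a point with density proportional to $(y(1-y))^{-2/3}$. Apply the claim to five points equally spaced by length on a weighted disk of perimeter $5\epsilon$. By re-rooting invariance, the following event has probability at least a universal $p>0$: when the curve first hits the boundary at length more than $\epsilon$ from the root, it does so at length more than $2\epsilon$.

The explored set meets the boundary only through cores and the pockets they cut off. By Lemma 4.3, on this event the block is a split or ends by rule 2, up to an error that vanishes with $x$. Hence
$$\epsilon^{-3/2}|G|+\Pi(\bar\Delta\ge\epsilon)\ge C^{-1}. \tag{5.2}$$

Rescale to $\epsilon=1$. The pairs $(\Pi,G)$ satisfying (5.1) and (5.2) form a compact set, so it suffices to exclude $G=0$. In that case $\int(1+\bar\Delta/\ell)^{-5/2}d\Pi=1$ for all large $\ell$. Expanding to second order in $1/\ell$ gives $\int\bar\Delta^2d\Pi=0$, contradicting (5.2). ∎

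Now mark a root and a target, and run blocks successively in the piece containing the target. Let $(L_k,R_k)$ be its boundary lengths after $k$ blocks. Stop when $\min(L_k,R_k)\le3\epsilon$, or after $\epsilon^{-2}$ blocks. We call this the *chain*.

**Proposition 5.2.** *Let $\delta\to0$ and then $\epsilon\to0$, giving each block duration $|G|$. For every $\rho>0$, the chain converges in law to the process (P), up to the time when $L+R\le\rho$. The perimeters and areas of the pieces split off converge jointly to those of the bubbles in (P), with areas multiplied by $K$.*

*Proof.* Define a symmetric measure on increments by
$$\mathsf p=\Pi+\iint_{2\epsilon}^\infty\Big[(s+\Delta^L)^{-5/2}\,\boldsymbol\delta_{(-s,\Delta^R)}+(s+\Delta^R)^{-5/2}\,\boldsymbol\delta_{(\Delta^L,-s)}\Big]ds\,dG,$$
where $\boldsymbol\delta$ denotes a point mass. In the limit $\delta\to0$, the transition law of the chain is $\mathsf p$ weighted by $(1+\bar\Delta/\ell)^{-5/2}$ and restricted to keeping both lengths positive. For $L=R=\ell/2$, equation (5.1) reads
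$$\int(1+\bar\Delta/\ell)^{-5/2}\,\mathbf 1\{\Delta^L,\Delta^R>-\ell/2\}\,d\mathsf p=1.$$
Letting $\ell\to\infty$ gives $|\mathsf p|=1$. The terms of order $1/\ell$ then give $\int\bar\Delta\,d\mathsf p=0$. By symmetry, each coordinate is centered.

By Lemma 5.1, a unit of time contains $O(\epsilon^{-3/2})$ blocks, so the bounded parts of the increments contribute variance $O(\epsilon^{1/2})$. The large jumps occur in one coordinate at a time, with asymptotic rate $s^{-5/2}ds$. The $\mathsf p$-walk therefore converges to two independent $3/2$-stable processes with no upward jumps.

The transition weights telescope to the density in (P). That density is bounded and almost surely continuous while both lengths stay away from $0$, which gives the convergence of the chain. The statement about areas follows from Propositions 3.1 and 4.2(a). ∎

## 6 Ruling out degeneration of the embedding

By Proposition 3.1, the laws of $(\mu_h,\nu_h)$ under $\mathbf P_\delta$ are tight. Let $(\mu,\nu)$ be a subsequential limit.

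**Lemma 6.1.** *Almost surely, $\nu$ has no atoms and $\mu$ has no atom at the root.*

*Proof.* Suppose $\nu$ has an atom with positive probability. An atom lies outside one of the three closed arcs between cube roots of unity. So there are two disjoint arcs, with deterministic length coordinates and length $2\rho$ each, whose extremal distance tends to infinity with probability bounded below.

Run the chain between their midpoints, and map the disk to a horizontal strip with the target at $+\infty$. The two remaining boundary arcs face each other across a rectangle whose width tends to infinity.

Fix $\epsilon$ and a large $T$. Place $N+1$ disjoint windows of width $4T$ in the rectangle, where $N=\lceil\epsilon^{-2}\rceil$. By Proposition 5.2, the chain explores past the rectangle with probability tending to one as $\epsilon\to0$. It has at most $N$ blocks. So some window is untouched before some block $k$ and is passed entirely during that block.

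By domination, the probability that a cluster spans width $T$ at a given place in a window tends to $0$ as $T\to\infty$. Cores are negligible by Lemma 4.3. Hence the curve of block $k$ crosses the first half of the window. By scale invariance, an $\mathrm{SLE}_6$ crossing a long rectangle touches both of its long sides with probability tending to one. We may take a union bound over the at most $N(N+1)$ choices of block and window, and then let $T\to\infty$.

Thus the root at the start of block $k$ is within length $\epsilon$ of both facing arcs. Let $\epsilon\to0$ and apply Proposition 5.2. We find that the curve in (P) is, with positive probability, on the left and right boundaries at the same time, away from its endpoints. This is impossible.

Since $\nu$ has no atoms, the embeddings defined by any two triples of distinct length coordinates differ by a tight family of Möbius maps. By re-rooting invariance, we may embed using an independent triple and regard the root as a sample from $\nu$. Such a sample is almost surely not an atom of $\mu$. ∎

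By scaling, Lemma 6.1 applies to any weighted disk whose perimeter stays in a compact subset of $(0,\infty)$.

**Lemma 6.2.** *Almost surely $\mu$ has full support. The largest diameter of a CLE loop in the weighted disk tends to $0$ in probability.*

*Proof.* Fix a ball $B$ with closure in $\mathbb D$. Let $p_0,\dots,p_{11}$ be boundary points equally spaced by length, and take $p_6$ as target. By Lemma 6.1, we may work on the event that their Euclidean separations are at least some fixed $r_0$.

We peel along three independent $\mathrm{SLE}_6$ curves in $\mathbb D$, in turn:

1. From $p_3$, until the explored set touches the boundary outside $(p_2,p_4)$.
2. From $p_9$, until the newly explored set touches the boundary outside $(p_8,p_{10})$.
3. From $p_0$.

We abandon the procedure if the next starting point is swallowed, and we stop if $(p_5,p_7)$ is touched.

Consider the following event, for a small fixed $r$. All clusters have diameter less than $r$, and the curves follow prescribed paths to within $r$. The first two paths are disjoint fingers reaching into $\frac12B$ and returning to $(p_4,p_5)$ and $(p_7,p_8)$ respectively. The third enters $\frac12B$ between the fingers and, staying there, crosses the first fingertip and then the second. The resulting five strands each cross the annulus $B\setminus\frac34B$ once, radially and well apart.

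By (B), (S), domination and compactness, this event has conditional probability at least some $p>0$ given $h$, uniformly in $\delta$.

On this event, a pocket containing $(p_1,p_2)$ is cut off at a time $T_1$. A pocket containing $(p_{10},p_{11})$ is cut off later. Let $T_2$ be the first time after $T_1$ at which the domain splits into two parts of perimeter at least $1/12$. It is no later than the second of these events.

Every pocket cut off during $(T_1,T_2)$ lies in $B$. Indeed, such a pocket otherwise contains a path crossing the annulus. If this path runs alongside a strand, then the strand and the small sets attached to it lie on just one side of the path. In all cases the pocket contains one of the five sectors between the strands. But two sectors are inside the fingers, and the other three are joined to $(p_1,p_2)$, $(p_{10},p_{11})$ and $(p_5,p_7)$.

By Proposition 4.2(c) and (3.2), splits into two parts of perimeter at least $1/12$ occur at a bounded rate. Pockets of perimeter in $[\rho,2\rho]$ occur at rate at least $C^{-1}\rho^{-3/2}$. So, outside an event of probability $C\rho^{3/2}$, such a pocket precedes $T_2$. For fixed $\rho$, its area is less than $m$ with limiting probability $o(1)$ as $m\to0$. Hence
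$$p\cdot\limsup_{\delta\to0}\mathbf P_\delta[\mu_h(B)<m,\ \text{separations}\ge r_0]\le C\rho^{3/2}+o(1).$$
Letting $m$, then $\rho$, then $r_0$ tend to $0$ proves that $\mu$ has full support.

Finally, by (B) and domination, with high probability every cluster of diameter above $r$ contains a Brownian loop that surrounds a ball of some fixed radius. With high probability every such ball has area greater than $\delta$, so no such cluster exists. ∎

## 7 Recovering the conformal structure from the topology

**Proposition 7.1.** *Let $\eta,\eta'$ be space-filling $\mathrm{SLE}_6$ loops in $\mathbb D$, coupled arbitrarily. Suppose $\psi$ is an orientation-preserving homeomorphism of $\overline{\mathbb D}$ with $\psi\circ\eta=\eta'$ up to time change. Then $\psi$ is almost surely conformal.*

*Proof.* Parametrize each curve by Lebesgue area, and write $|\cdot|$ for Lebesgue measure. For a path $f$ on an interval $I$, let $N_r(f;I)$ be the largest number of non-overlapping subintervals $[s,t]$ with $|f(t)-f(s)|\ge r$. This count does not depend on the parametrization. Under concatenation it is superadditive, and additive up to an error of one.

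*Step 1: counting oscillations.* Let $\xi$ be whole-plane space-filling $\mathrm{SLE}_6$. It has stationary increments and Brownian scaling, it is rotation invariant, and $\operatorname{diam}\xi[0,1]$ has all moments [HS1]. By Kolmogorov's criterion, $N_1(\xi;[0,1])$ is integrable. Superadditivity and scaling give a constant $k\in(0,\infty)$ with
$$M^{-1}\,\mathbb EN_1(v\cdot\xi;[0,M])\to k|v|^2\qquad(M\to\infty,\ v\in\mathbb R^2).$$
The increments are ergodic. Indeed, an invariant event depends only on the curve after it has swallowed a large ball. It therefore depends only on the generating GFF outside that ball, and this tail is trivial [HS1, Lemma 2.2].

Write $f^{t,r}(s)=r^{-1}(f(t+r^2s)-f(t))$ for $s\in[0,M]$. Fix countably many values of $M$ and countably many nonnegative integrable functionals $\Phi$. By the ergodic theorem and scaling, there is a deterministic sequence $r\to0$ along which, almost surely,
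$$\int_I\Phi(\xi^{t,r})\,dt\to|I|\,\mathbb E\Phi(\xi|_{[0,M]})\quad\text{for all bounded intervals }I. \tag{7.1}$$
For bounded $\Phi$, this extends to measurable subsets of $I$.

The segments of the curve in a ball are determined by the GFF in a slightly larger ball [GMS, Lemma 2.4]. By local absolute continuity, (7.1) holds for $\eta$ and $\eta'$ on compact intervals during which they stay in $\mathbb D$.

Cut $I$ into intervals of length $Mr^2$ and average over the position of the grid. Up to moving the endpoints of $I$ by $Mr^2$, this gives
$$\frac1M\int_IN_1(f^{t,r})\,dt\le r^2N_r(f;I)\le\frac1M\int_I\big(N_1(f^{t,r})+1\big)\,dt. \tag{7.2}$$
Hence, for rational $v$,
$$r^2N_r(v\cdot\eta;I)\to k|v|^2|I|, \tag{7.3}$$
and the same holds for $\eta'$.

*Step 2: $\psi\in W^{1,1}_{\rm loc}$.* Let $S\subset S^+$ be concentric squares with closures in $\mathbb D$. Cover $\eta^{-1}(\overline S)$ by finitely many disjoint time intervals with images in $S^+$. Fix a rational $q>0$, and cut these intervals whenever $\eta$ has moved by $r$ or $\psi\circ\eta$ has moved by $qr$. By (7.3), the number of segments is asymptotically at most $Cr^{-2}(|S^+|+q^{-2}|\psi(S^+)|)$.

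Each segment meets a set of horizontal lines of measure at most $2r$, and its image has diameter at most $2qr$. By Fatou's lemma, the variation of $\psi$ along horizontal lines in $S$ has integral at most $C(q|S^+|+q^{-1}|\psi(S^+)|)$. The same holds for vertical lines.

So the distributional derivative of $\psi$ is a measure, and its mass on any Borel set $E$ is at most $C(q|E|+q^{-1}|\psi(E)|)$. Letting $q\to\infty$ shows that it is absolutely continuous. By the Gehring–Lehto theorem [HK], $\psi$ is differentiable almost everywhere.

*Step 3: the sharp energy bound.* Let $u=\operatorname{Re}\psi$. For rational $v$, $\theta>0$ and $M'$, consider the bounded functional
$$\Phi_v(f)=\min\{N_{1+\theta}(v\cdot f),M'\}\,\mathbf 1\{\operatorname{diam}f\le M'\}.$$
Suppose $u$ is differentiable at $\eta(t)$ with $|\nabla u-v|\le\theta/(4M')$. Then $N_1((u\circ\eta)^{t,r})\ge\Phi_v(\eta^{t,r})$ for all small $r$.

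Partition $I$ according to a choice of such a $v$. Apply (7.1) on each part, and use the lower bound in (7.2). Letting $M'\to\infty$, then $M\to\infty$, then $\theta\to0$ gives
$$\liminf r^2N_r(u\circ\eta;I)\ge k\int_{\eta(I)}|\nabla u|^2.$$
But $u\circ\eta$ is $\operatorname{Re}\eta'$ up to time change. By (7.3), the left side equals $k|\psi(\eta(I))|$. Summing over intervals yields $\int_{\mathbb D}|\nabla u|^2\le\pi$, and likewise for $\operatorname{Im}\psi$.

Thus $\psi$ is a $W^{1,2}$ homeomorphism, so its Jacobian $J$ has integral $\pi$ [HK]. It follows that
$$4\int|\bar\partial\psi|^2=\int\big(|D\psi|^2-2J\big)\le0.$$
By Weyl's lemma, $\psi$ is conformal. ∎

## 8 Relating the limit to pure LQG

We iterate the chain. The whole disk is the *cell* of generation $0$. In each cell, choose a target uniformly by length and run the chain from the root. The pieces split off are the cells of the next generation. We stop after $1/\epsilon$ generations, so the number of blocks is bounded for fixed $\epsilon$.

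We realize subsequential limits almost surely. If $\zeta_n\to\zeta$ and all have the same law, then by Lusin's theorem any measurable function of $\zeta_n$ converges in probability. We apply this to hitting times, bubbles and their uniformizing maps. Components are taken relatively open in $\overline{\mathbb D}$, since we have not yet shown that $\mu(\partial\mathbb D)=0$.

### 8.1 Removing the cutoff

**Lemma 8.1.** *For fixed $\epsilon$, the construction has a subsequential limit as $\delta\to0$ of the following form. Each cell carries a non-atomic boundary measure and a curve $\eta$. Given $(\mu,\nu)$ and the earlier data, $\eta$ is a chordal $\mathrm{SLE}_6$ from the root to the target. There are times $0=T_0\le T_1\le\cdots$ such that:*

*(a) The unexplored component $D_k$ at time $T_k$ carries a boundary measure with left and right lengths $(L_k,R_k)$.*

*(b) The pieces of block $k+1$ are $D_{k+1}$ and, for a split, the bubble closed at $T_{k+1}$. Each inherits the measure of $D_k$ on their common boundary. The rest of its boundary lies on $\eta[T_k,T_{k+1}]$ and has length at most $4\epsilon$.*

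*(c) The area of each piece converges to its $\mu$-measure.*

*Proof.* We treat one block at a time. Uniformize its initial domain by three points specified by length. By induction, this domain has a nondegenerate limit. By Lemmas 4.3 and 6.2 and the Beurling estimate, the cores and loops have vanishing diameter in these coordinates too.

Let $\zeta_n$ be the curve of the block, and let $\sigma_n$ be the time at which the block stops it. The curve has not touched the boundary beyond length $\epsilon$ from the root, so $\sigma_n$ is tight by Lemma 6.1. Pass to a limit $(\zeta,\sigma)$.

A piece $V_n$ is a complementary component of $\zeta_n[0,\sigma_n]$ together with attached continua of vanishing diameter. Its boundary contains an old arc of length at least $\epsilon$ that the curve has not touched. By Lemma 6.1, this arc does not degenerate. Seen from near this arc, $V_n$ converges in the Carathéodory sense to a component $V$ of the complement of $\zeta[0,\sigma]$.

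The new root is joined to the tip of $\zeta_n$ through the last core. By the Beurling estimate, it converges to the prime end $\zeta(\sigma)$. For a split, $\zeta(\sigma)$ is the limit of the landing points, so $\sigma$ closes a bubble.

No other component survives inside $V_n$. A component closed before $\sigma$ is also closed in the approximation. A component other than $V$ closed at time $\sigma$ has positive area by Lemma 6.2. If it stayed in $V_n$, that area would concentrate at the root in the coordinates of $V_n$. This contradicts Lemma 6.1 for the weighted disk $V_n$.

The curve $\zeta$ has zero area, because it is independent of the area measure and its starting point is not an atom. This proves (c). Parts (a) and (b) follow because the uniformizing maps converge across the open old arc, by reflection.

Finally, concatenate the driving functions of the blocks in a cell, with the appropriate Brownian rescalings, and continue independently after the chain stops. Before the limit, the result drives an $\mathrm{SLE}_6$ independent of the field and the earlier data. By the convergence of the rooted domains, the limiting block curves are successive segments of that $\mathrm{SLE}_6$. ∎

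### 8.2 Removing the blocks

Now let $\epsilon\to0$. For comparison, perform the same recursion on a $\sqrt{8/3}$-quantum disk, using complete chordal $\mathrm{SLE}_6$ curves. We denote its objects by primes.

By Proposition 5.2, the limiting length processes in all generations have the law of the primed ones. Given the lengths up to generation $n$, the limiting areas of the cells of generation $n$ also have the primed law, multiplied by $K$.

The areas of the children of a cell sum to at most the area of the cell. Both quantities have the law of $KA'$ times the squared perimeter, so they are equal. We can therefore couple the two constructions so that all length processes agree and all areas agree up to the factor $K$.

**Lemma 8.2.** *In this limit, each cell $C$ is a Jordan domain carrying a conditionally independent chordal $\mathrm{SLE}_6$ curve $\eta$, whose bubbles are the children of $C$. There is a homeomorphism from $\partial C\cup\eta$ onto $\partial C'\cup\eta'$ that takes $\eta$ to $\eta'$ up to time change. It preserves the length measures on the boundaries of $C$ and of its children.*

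*Proof.* We argue by induction on the generation, in coordinates that uniformize $C$. The hypothesis is that the measures of the cell converge, that the limiting boundary measure has no atoms, and that the limiting area measure has full support and no atom at the root. Section 6 gives this in generation $0$.

*Matching the bubbles.* The curves converge to an $\mathrm{SLE}_6$ curve $\eta$ of zero area. Hence the areas of their bubbles converge in $\ell^1$. Each jump of $(L,R)$ comes from a piece with positive limiting area, so it corresponds to a bubble of $\eta$. These bubbles carry all the area, and every bubble has positive area. The correspondence is therefore a bijection.

It preserves order, and both the jump times and the closing times are dense. So it extends to an increasing homeomorphism of time, to which the map $k|G|\mapsto T_k$ converges. We use it to give $\eta$ and $\eta'$ the same parametrization.

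*Locating boundary points.* Take a point on the left boundary of $D_k$ at length $y$ from the target. Lemma 8.1 leaves two possibilities:

- It lies on $\partial C$ at length $y$ from the target, and $L_i\ge y$ for all $i\le k$.
- It lies on $\eta[T_{j-1},T_j]$ for some $j\le k$, with $L_j\le y+4\epsilon$ and $L_i\ge y$ for $j\le i\le k$.

Let $t$ be a jump time of $L$, and let $y\in[L_t,L_{t-}]$ not be a local minimum value of $L$ before $t$. This covers almost every $y$. It also covers $y=L_t$ almost surely, since the jump size has a density.

In the limit, the point at position $y$ on the bubble closed at $t$ is $\eta(s)$, where $s$ is the unique time with $L_s=y$ and $L\ge y$ on $[s,t)$. If there is no such time, it is a point of $\partial C$ at length $y$ from the target. The same rule describes the bubble of $\eta'$. The right side is treated symmetrically.

*Matching the contacts.* Take $y=L_t$. At each closing time, either both curves hit the boundary at the same length position, or both return to their positions at the same earlier time. By (S), these alternatives are exclusive and the earlier time is unique. Also by (S), all contacts are limits of contacts at closing times. Hence $\eta$ and $\eta'$ have the same double-point pairs and the same boundary hitting times, at the same length positions.

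The boundary measure of $C$ has full support. Otherwise, with positive probability the independent curve $\eta$ would hit two distinct points of an arc of length zero. This would give $\eta'$ a boundary double point.

Matching the boundaries by length and the curves by time now defines the required homeomorphism. The rule above, for almost every $y$, shows that it carries the limiting boundary measure of each bubble to the primed one. In particular that measure has no atoms. The uniformizing maps of the bubbles converge uniformly, and their roots lie on $\eta$. So the induction hypothesis holds for the children. ∎

*Proof of Theorem 1.2.* Integrability of the weight is part of Proposition 3.1. It remains to identify an arbitrary subsequential limit $(\mu,\nu)$.

In the primed construction, follow the cells containing an area-typical point. The ratio of successive areas is less than one, and by scaling its law does not depend on the generation. So these areas tend to $0$. Hence the largest area in generation $n$ tends to $0$ in both constructions. Since both area measures have full support, the largest Euclidean inradius tends to $0$ as well.

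Complete the first $n$ generations to a branching $\mathrm{SLE}_6$. Each cell is then the image of a time interval under the associated space-filling curve. That curve is uniformly continuous, and the image of every interval has nonempty interior. So the largest cell diameter tends to $0$, and each construction defines a branching $\mathrm{SLE}_6$.

The homeomorphisms of Lemma 8.2 are compatible, because they preserve boundary lengths. As the cells shrink in both constructions, they extend to an orientation-preserving homeomorphism $\psi$ of $\overline{\mathbb D}$. It carries one branching curve to the other, and hence one space-filling curve to the other. By Proposition 7.1, $\psi$ is conformal.

We have $\psi_*\nu=\nu'$, and $\psi$ takes root to root. So it fixes the three cube roots of unity and is the identity. In each generation the cells carry all the area, and $\mu(C)=K\mu'(C')$ for each of them. Their diameters tend to $0$, so $(\mu,\nu)=(K\mu',\nu')$. ∎

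## 9 Open questions

**Question 9.1.** Does Theorem 1.2 hold when the cutoff is placed on the Liouville duration of individual loops?

That weight also factors over CLE loops and satisfies domination. The main missing input is Proposition 3.1: one must show that a critical counterterm exists and gives finite variance and finite mean area.

**Question 9.2.** Does weighting by $Z_\delta^{-\theta}$, for $\theta\in(0,1)$ and with a suitable counterterm, produce central charge $(1-\theta)\mathbf c$?

This weight no longer factors over CLE loops.

**Question 9.3.** Does the theorem extend to $\mathbf c=1$, to the sphere, and to convergence of the rescaled LQG distance function?

## References

[ACSW] M. Ang, G. Cai, X. Sun, B. Wu. SLE loop measure and Liouville quantum gravity. arXiv:2409.16547.

[AG] M. Ang, E. Gwynne. Liouville quantum gravity surfaces with boundary as matings of trees. arXiv:1903.09120.

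[APPS] M. Ang, M. Park, J. Pfeffer, S. Sheffield. Brownian loops and the central charge of a Liouville random surface. *Ann. Probab.* 50 (2022).

[ARS] M. Ang, G. Remy, X. Sun. FZZ formula of boundary Liouville CFT via conformal welding. *J. Eur. Math. Soc.*

[BBCK] J. Bertoin, T. Budd, N. Curien, I. Kortchemski. Martingales in self-similar growth-fragmentations and their connections with random planar maps. *Probab. Theory Related Fields* (2018).

[BBG] G. Borot, J. Bouttier, E. Guitter. A recursive approach to the $O(n)$ model on random maps via nested loops. *J. Phys. A* (2012).

[BK] N. Berestycki, J. Klein. Spectral expansion of LQG heat trace and KPZ scaling. arXiv:2606.26958.

[BW] N. Berestycki, M. D. Wong. Weyl's law in Liouville quantum gravity. arXiv:2307.05407.

[CCM] L. Chen, N. Curien, P. Maillard. The perimeter cascade in critical Boltzmann quadrangulations decorated by an $O(n)$ loop model. *Ann. Inst. Henri Poincaré D* (2020).

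[Cu] N. Curien. A glimpse of the conformal structure of random planar maps. *Comm. Math. Phys.* (2015).

[DMS] B. Duplantier, J. Miller, S. Sheffield. Liouville quantum gravity as a mating of trees. *Astérisque* 427 (2021).

[GHS] E. Gwynne, N. Holden, X. Sun. Mating of trees for random planar maps and Liouville quantum gravity: a survey. arXiv:1910.04713.

[GM1] E. Gwynne, J. Miller. Chordal SLE$_6$ explorations of a quantum disk. arXiv:1701.05172.

[GM2] E. Gwynne, J. Miller. Characterizations of SLE$_\kappa$ for $\kappa\in(4,8)$ on Liouville quantum gravity. arXiv:1701.05174.

[GMS] E. Gwynne, J. Miller, S. Sheffield. Harmonic functions on mated-CRT maps. *Electron. J. Probab.* (2019).

[HK] S. Hencl, P. Koskela. *Lectures on Mappings of Finite Distortion.* Springer, 2014.

[HL] N. Holden, M. Lehmkuehler. Liouville quantum gravity weighted by conformal loop ensemble nesting statistics. arXiv:2204.09905.

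[HS1] N. Holden, X. Sun. SLE as a mating of trees in Euclidean geometry. arXiv:1610.05272.

[HS2] N. Holden, X. Sun. Convergence of uniform triangulations under the Cardy embedding. *Acta Math.* (2023).

[HY] N. Holden, P. Yu. The circle packing and Riemann uniformization embedding of the tree-weighted planar maps converges to Liouville quantum gravity. arXiv:2610.10505.

[JS] P. Jones, S. Smirnov. Removability theorems for Sobolev functions and quasiconformal maps. *Ark. Mat.* (2000).

[LSW] G. Lawler, O. Schramm, W. Werner. Values of Brownian intersection exponents I. *Acta Math.* (2001).

[Mi] J. Miller. Tightness of approximations to the chemical distance metric for simple conformal loop ensembles. arXiv:2112.08335.

[MR] M. Mourichoux, A. Riera. Scaling limits for peeling explorations of the Brownian half-plane. arXiv:2610.28445.

[MS] J. Miller, S. Sheffield. Imaginary geometry IV. *Probab. Theory Related Fields* (2017).

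[MSW] J. Miller, S. Sheffield, W. Werner. Simple conformal loop ensembles on Liouville quantum gravity. arXiv:2002.05698.

[MW] J. Miller, H. Wu. Intersections of SLE paths: the double and cut point dimension of SLE. *Probab. Theory Related Fields* (2017).

[OA] OpenAI. Canonical conformal limits of subcritical FK planar maps. Preprint, 2026.

[PPS] M. Park, J. Pfeffer, S. Sheffield. Brownian loops on non-smooth surfaces and the Polyakov–Alvarez formula. Preprint, 2023.

[RV] R. Rhodes, V. Vargas. Gaussian multiplicative chaos and applications: a review. *Probab. Surv.* (2014).

[SW] S. Sheffield, W. Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. *Ann. of Math.* (2012).

[TY] H. Tran, Y. Yuan. A support theorem for SLE curves. *Electron. J. Probab.* (2020).
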